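\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SO}{\mathcal{O}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\rat}{\dashrightarrow}

\title{Rational models of surfaces\\ over an arbitrary field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Biswas and Huisman proved that two real rational surfaces with diffeomorphic real loci are related by a birational map that is biregular at all real points. We solve the corresponding classification problem over every field $k$ that is not algebraically closed. Up to birational maps biregular at all $k$-points, smooth rational surfaces are classified by one integer $b\geq-1$. There are two explicit exceptions, which occur when $k$ has no proper extension of odd degree, or no quadratic extension. The real theorem is an instance of the first. Over a finite field, two rational surfaces are isomorphic near their rational points if and only if they have the same number of rational points.
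\end{abstract}

\begin{quote}\small
\textit{MSC 2020:} 14E05, 14J26, 14G05, 14P25\\
\textit{Keywords:} rational surface, rational model, birational map, rational point, del Pezzo surface, Sarkisov link, transitivity
\end{quote}

\section{Introduction}

By a theorem of Comessatti \cite{Com}, the real locus of a smooth projective rational surface over $\R$ is a sphere, a torus, or a nonorientable surface. Biswas and Huisman \cite[Theorem 1.2]{BH} showed that this locus determines the surface up to birational maps that are biregular at all real points. Their theorem can be stated without topology. Up to such maps, a real rational surface is the quadric $x^2+y^2=zw$, or $\P^1\times\P^1$, or the blow-up of $\P^2$ at $m$ real points, and in the last case only the number $m$ matters.

Several refinements have been obtained over $\R$. Huisman and Mangolte \cite{HM} proved that the group of these maps acts $n$-transitively on the real locus for all $n$. Koll\'ar and Mangolte \cite{KM} proved that it is dense in the diffeomorphism group, and Blanc and Mangolte \cite{BM} classified the geometrically rational real surfaces. Over finite fields, the corresponding group of transformations of $\P^2$ was studied in \cite{Can,ALNZ}. To our knowledge, the classification itself has not been carried out over other fields. We do so here for all fields, finite and imperfect ones included.

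Throughout, $k$ is a field that is not algebraically closed. A \emph{surface} is a regular projective surface that is birational to $\P^2$ over $k$. The classification concerns smooth surfaces, but over an imperfect field the proofs pass through regular ones. A closed point is \emph{rational} if its residue field is $k$.

\begin{dfn}
A birational map $X\rat Y$ is an \emph{equivalence} if it restricts to an isomorphism between an open set containing $X(k)$ and an open set containing $Y(k)$. If there is an equivalence, we write $X\approx Y$.
\end{dfn}

By resolution of indeterminacies, a map is an equivalence exactly when it is composed of blow-ups of nonrational points and their inverses. For $k=\R$ this is the notion of isomorphic models of \cite{BH}.

The topology of the real locus is replaced by the following integer. Factor a birational map $\P^2\rat X$ into blow-ups and blow-downs of closed points. The \emph{Betti number} of $X$ is
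\[
b(X)=1+\#\{\text{rational points blown up}\}-\#\{\text{rational points blown down}\}.
\]
It does not depend on the choices (Proposition~\ref{prb}). Over a perfect field this is a case of the theorem of Lin, Shinder and Zimmermann on factorization centres \cite[Theorem 3.4]{LSZ}. For $k=\R$ one has $b(X)=\dim H_1(X(\R),\Z/2)$.

For a quadratic extension $L/k$ with norm form $N$, let $Q_L\subset\P^3$ be the quadric $N(x,y)=zw$. For a separable quintic extension $M/k$, let $D_M$ be the smooth del Pezzo surface of degree $5$ whose five pencils of conics are permuted like the embeddings of $M$. Both have Betti number $0$.

\begin{thm}\label{thmain}
Let $k$ be a field that is not algebraically closed.
\begin{enumerate}
\item Equivalent surfaces have the same Betti number. Among smooth surfaces, every value $b\geq1$ occurs. The value $0$ occurs if and only if $k$ has a separable extension of degree $2$ or $5$. The value $-1$ occurs if and only if $k$ has separable extensions of both degrees $2$ and $3$. No other value occurs.
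\item Two smooth surfaces with the same Betti number are equivalent, with precisely the following exceptions.
\begin{enumerate}
\item If $k$ has no extension of odd degree $>1$, there are two classes with $b=2$, those of $\P^1\times\P^1$ and of the blow-up of $\P^2$ at a rational point. Moreover, $L\mapsto Q_L$ is a bijection from the isomorphism classes of separable quadratic extensions to the classes with $b=0$.
\item If $k$ has no quadratic extension, $M\mapsto D_M$ is a bijection from the isomorphism classes of separable quintic extensions to the classes with $b=0$.
\end{enumerate}
\end{enumerate}
\end{thm}

For $k=\R$ we recover the theorem of Biswas and Huisman. The distinction between the torus and the Klein bottle persists exactly over the fields without proper extensions of odd degree. Over those fields there is one ``sphere'' for each separable quadratic extension. Over the fields of arithmetic the answer is simpler than over $\R$.

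\begin{cor}\label{comain}
Let $k$ be a finite field, a global field or a nonarchimedean local field. Then $b$ is a bijection from the equivalence classes of smooth surfaces onto the integers $\geq-1$. Two surfaces over a finite field are equivalent if and only if they have the same number of rational points.
\end{cor}

As in \cite{BH}, we begin with the Minimal Model Program. We use it in the form given by Iskovskikh \cite{Isk79,Isk96} and extended to all fields by Bernasconi, Fanelli, Schneider and Zimmermann \cite{BFSZ}. Two problems then remain.

The first is to show that a blow-up of $\P^2$ at rational points, possibly infinitely near, depends only on their number. The real proof separates the points and moves them around. This cannot work over a finite field, where there may be more points to blow up than there are points in the plane. We gather them into a single chain instead, with the help of an extension of odd degree. If there is no such extension, then $k$ is infinite and we prove an $n$-transitivity statement for $\P^2$.

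The second problem is to compare the minimal del Pezzo surfaces of degrees $8$, $6$ and $5$. Over $\R$ there is only one of them, but in general there are infinitely many.

The paper is organized as follows. Section~\ref{seHirz} treats Hirzebruch surfaces. In Section~\ref{semmp} we construct the invariant $b$ and reduce to a list of models. Sections~\ref{seodd} and~\ref{setrans} solve the first problem, and Section~\ref{sedp} solves the second. The proof of Theorem~\ref{thmain} is completed in Section~\ref{semain}, and Section~\ref{sefields} discusses particular fields.

We write $k^s$ for a separable closure, $G$ for its Galois group, $X^s$ for $X\times_kk^s$, and $B_pX$ for the blow-up of $X$ at $p$. We often use that an equivalence $\varphi\colon X\rat Y$ induces an equivalence $B_pX\rat B_{\varphi(p)}Y$ for every $p\in X(k)$.

\section{Hirzebruch surfaces}\label{seHirz}

Let $z$ be a closed point of $\P^1$ of degree $d>1$. The curve $C=\P^1\setminus\{z\}$ is affine and contains all rational points. Hence an isomorphism over $C$ between two surfaces ruled over $\P^1$ is an equivalence. We call such equivalences, and their compositions, \emph{fibrewise}. Put $\F_n=\P(\SO\oplus\SO(n))$. The following extends \cite[Proposition 2.1]{BH}.

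\begin{lem}\label{leHirz}
The surface $\F_n$ is fibrewise equivalent to $\F_0$ or $\F_1$, according to the parity of $n$. If $k$ has an extension of odd degree $>1$, then every $\F_n$ is fibrewise equivalent to $\F_0$. Otherwise $\F_0\not\approx\F_1$.
\end{lem}

\begin{proof}
A vector bundle on the affine curve $C$ is determined by its rank and determinant. So $\SO\oplus\SO(n+2)$ and $\SO(1)\oplus\SO(n+1)$ are isomorphic on $C$, which gives $\F_{n+2}\approx\F_n$. Since $\SO(d)$ is trivial on $C$, we also have $\F_{n+d}\approx\F_n$. If there is an extension of odd degree $>1$, we can take $d$ odd.

If there is none, every nonrational point has even degree $e$. Blowing it up adds to the Picard lattice an orthogonal summand generated by a class of square $-e$. So evenness of the lattice $\Pic X$ is invariant under equivalence. It holds for $\F_0$ and fails for $\F_1$.
\end{proof}

A \emph{chain} of length $i$ on a smooth surface is a closed subscheme isomorphic to $\operatorname{Spec}k[t]/(t^i)$. A chain of length $1$ is a rational point, and a chain of length $0$ is empty. To \emph{blow up} a chain is to perform the $i$ successive blow-ups of rational points that follow a smooth curve germ containing it. A chain is \emph{transversal} to a ruling $\pi$ if $\pi$ embeds it in $\P^1$.

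\begin{lem}\label{lefibre}
Let $\pi$ be one of the two rulings of $\F_0$. Let $Z,Z'$ be chains of the same length, transversal to $\pi$ and supported over the same point $x$. Let $\Sigma\subset\P^1(k)\setminus\{x\}$ be finite and let $r\geq1$. Then some fibrewise self-equivalence of $\F_0$ takes $Z$ to $Z'$ and is the identity to order $r$ along the fibres over $\Sigma$.
\end{lem}

\begin{proof}
The two chains are graphs of points of $\P^1(R)$, where $R=\SO_{\P^1,x}/\mathfrak m_x^i$. Since $R$ is local, $\SL_2(R)$ acts transitively on $\P^1(R)$ and is generated by elementary matrices. By the Chinese remainder theorem, an elementary matrix lifts to an elementary matrix over $\SO(C)$ that is the identity to order $r$ along $\Sigma$.
\end{proof}

\begin{lem}\label{lemove}
Let $o\in\F_0(k)$ and $r\geq1$. The self-equivalences of $\F_0$ that are the identity to order $r$ at $o$ act transitively on the chains of a given length supported away from $o$.
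\end{lem}

\begin{proof}
Choose coordinates with $o=(0,0)$. We apply Lemma~\ref{lefibre}, for either ruling, in fibres that do not contain $o$. In at most two steps the support of a chain is moved to $(1,1)$. The chain is then transversal to at least one ruling, so one more step takes it into the diagonal.
\end{proof}

\section{Rational models}\label{semmp}

Every surface has a birational morphism onto a Mori fibre space. The two extremal contractions of a del Pezzo surface of Picard rank $2$ form a Sarkisov link. We use the following result, due to Iskovskikh \cite{Isk96} for perfect fields.

\begin{thm}[{\cite[Theorems A and C]{BFSZ}}]\label{thlinks}
The rational Mori fibre spaces of dimension two are:
\begin{enumerate}
\item[(i)] $\P^2$, and quadrics and del Pezzo surfaces of degree $6$ or $5$ that have Picard rank one;
\item[(ii)] the $\F_n$, conic bundles of degree $5$ obtained by blowing up a point of degree $4$ on $\P^2$, and conic bundles of degree $6$ obtained by blowing up a point of degree $2$ on a quadric from (i).
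\end{enumerate}
Every birational map between them is composed of isomorphisms and Sarkisov links. Every link is of one of the following kinds:
\begin{enumerate}
\item[(a)] the blow-up $\F_1\to\P^2$, one of the blow-ups in (ii), or an inverse of these;
\item[(b)] an elementary transformation between conic bundles of the same degree;
\item[(c)] the exchange of the rulings of $\F_0$;
\item[(d)] a map $S\leftarrow T\to S'$, where $S,S'$ are in (i) and $T$ is a del Pezzo surface that is the blow-up of a closed point on each of them.
\end{enumerate}
\end{thm}

\begin{lem}\label{lenum}
In a link of kind (d), let $d,d'$ be the degrees of the centres on $S,S'$. If $K_S^2=K_{S'}^2$, then $d=d'$. If $K_S^2>K_{S'}^2$, then $(K_S^2,K_{S'}^2;d,d')$ is one of
\[
(9,8;2,1),\qquad(9,5;5,1),\qquad(8,6;3,1),\qquad(8,5;5,2).
\]
\end{lem}

\begin{proof}
The Picard group of a rational surface is free. For $K_S^2=9,8,6,5$, a generator of $\Pic S$ has square $h=1,2,6,5$ respectively. Computing $K_T^2$ and the discriminant of $\Pic T$ from both sides gives $K_S^2-d=K_{S'}^2-d'$ and $hd=h'd'$. The statement lists the solutions in positive integers.
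\end{proof}

\begin{prop}\label{prb}
The Betti number is well defined and invariant under equivalence.
\end{prop}

\begin{proof}
Resolve a birational map $\psi\colon X\rat Y$ by morphisms $W\to X$ and $W\to Y$. Let $r$ and $r'$ be the numbers of rational points that they blow up, and put $c(\psi)=r-r'$. The number $r$ counts the curves on $W$ that are contracted in $X$ and in whose function field $k$ is algebraically closed, and similarly for $r'$. Any two resolutions are dominated by a third. It follows that $c(\psi)$ does not depend on $W$ and is additive under composition. It vanishes on equivalences.

Assign the numbers $1,0,-1,0$ to the surfaces in (i) of degrees $9,8,6,5$, and the numbers $2,0,1$ to the conic bundles in (ii) of degrees $8,6,5$. For every link, $c$ is the number assigned to the target minus the number assigned to the source. This is immediate for (a) and (c). In (b) the two centres have the same degree, and (d) follows from Lemma~\ref{lenum}. Hence $c$ vanishes on all birational self-maps of $\P^2$, which proves the proposition. The assigned numbers are the Betti numbers.
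\end{proof}

We now describe the surfaces in (i). Every surface has a rational point, by the Lang--Nishimura lemma. The form defining a quadric in (i) is therefore the sum of a hyperbolic plane and a binary form. The binary form is anisotropic, because the quadric contains no line. So the quadric is some $Q_L$, and it is smooth exactly when $L$ is separable.

Smooth del Pezzo surfaces split over $k^s$ \cite{Coo}. The split surface of degree $5$ has automorphism group $\mathfrak S_5$, so the smooth quintics in (i) are the $D_M$; all of these are rational (see \cite[\S3.1]{Sko}).

On a smooth surface of degree $5$ or $6$ in (i), no rational point lies on a line. Indeed, at most two lines pass through such a point. Their sum would be a Galois invariant effective class of square $\leq0$, which is impossible in Picard rank one.

The pair formed by the split sextic and a point off its lines is unique, and its automorphism group is $\mathfrak S_3\times\mathfrak S_2$. So the smooth sextics with a rational point and Picard rank one are the surfaces $D_{J,L}$, where $J$ and $L$ are separable extensions of degrees $3$ and $2$. The field $J$ describes the Galois action on the three conic classes $f_1,f_2,f_3$. The field $L$ describes the action on the classes $h_1,h_2$ of the two blow-downs to the plane. The proof of Lemma~\ref{lepoint} shows that every $D_{J,L}$ is rational.

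For a separable extension $F$, let $V_F$ be the permutation representation of $G$ over $\Q$ on the embeddings of $F$, modulo the trivial one. If $[F:k]$ is $2$, $3$ or $5$, then $V_F$ is irreducible, and it determines $F$ by \cite[Proposition 2.5]{LSZ}. For $S=Q_L$, $D_M$, $D_{J,L}$, the representation $\Pic(S^s)\otimes\Q$ is respectively
\[
\Q\oplus V_L,\qquad\Q\oplus V_M,\qquad\Q\oplus V_J\oplus V_L .
\]

Finally, if a smooth surface is the blow-up of a surface $S$ at a point, then the point is separable and $S$ is smooth. Indeed, if the point has inseparable degree $e$, a reduced geometric component of the exceptional curve has square $-1/e$, so $e=1$.

\begin{lem}\label{lepoint}
For every rational point $p$, one has $B_pQ_L\approx\P^2$ and $B_pD_M\approx\P^2$, and $B_pD_{J,L}$ is equivalent to a smooth quadric of Picard rank one.
\end{lem}

\begin{proof}
Projection from $p$ identifies $B_pQ_L$ with the blow-up of $\P^2$ at a point of degree $2$. On $D_M$ and $D_{J,L}$ there is one conic of each class through $p$. It is smooth, since $p$ lies on no line. After blowing up $p$, these conics become disjoint $(-1)$-curves forming one Galois orbit, of size $5$ or $3$. Contracting them is an equivalence. The result is a del Pezzo surface of Picard rank one with a rational point, and its degree is $9$ or $8$ respectively.
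\end{proof}

\begin{thm}\label{thlist}
Every smooth surface $X$ is equivalent to one of the following, where all field extensions are separable:
\begin{enumerate}
\item a surface obtained from $\P^2$ by $b(X)-1$ successive blow-ups of rational points, if $b(X)\geq1$;
\item $\F_0$, with $b=2$;
\item $Q_L$ or $D_M$, with $b=0$;
\item $D_{J,L}$, with $b=-1$.
\end{enumerate}
\end{thm}

\begin{proof}
By Theorem~\ref{thlinks}, $X$ is obtained by successive blow-ups from a smooth surface $S$ that is in (i) or is a Hirzebruch surface. Blow-ups of nonrational points are equivalences, and blow-ups of rational points can be transported along equivalences. So we may assume that all centres are rational. By Lemma~\ref{leHirz} we may replace $\F_n$ by $\F_0$ or $\F_1$. Now $\F_1$ and $B_p\F_0$ are blow-ups of $\P^2$ at rational points. If $S$ is $Q_L$, $D_M$ or $D_{J,L}$ and there is at least one blow-up, Lemma~\ref{lepoint} reduces the number of blow-ups. We conclude by induction.
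\end{proof}

\section{Fields with an extension of odd degree}\label{seodd}

In this section $k$ has an extension of odd degree $>1$. It may be finite.

Let $Y(i,j)$ be the blow-up of $\F_0$ along two chains of lengths $i$ and $j$ with distinct supports. By Lemma~\ref{lemove}, its equivalence class depends only on $i$ and $j$.

Call a fibre of a ruled surface a \emph{string of length $m$} if it is reduced and consists of curves $C_0,\dots,C_m$ isomorphic to $\P^1_k$, each meeting only its neighbours, transversally at one point. Take two transversal chains of lengths $l$ and $m-l$ at distinct points of one fibre of a Hirzebruch surface. Blowing them up gives a string of length $m$, in which the old fibre is $C_l$.

Conversely, given a string and any index $l$, we may contract $C_0,\dots,C_{l-1}$ and $C_m,\dots,C_{l+1}$, in this order. We call this \emph{contracting onto $C_l$}. It produces a smooth fibre carrying two transversal chains of lengths $l$ and $m-l$ with distinct supports. Since every Hirzebruch surface is fibrewise equivalent to $\F_0$, we obtain
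\begin{equation}\label{eqY}
Y(l,m-l)\approx Y(m,0)\qquad(0\leq l\leq m).
\end{equation}
Let $Y_m$ be the blow-up of $\F_0$ along a chain of length $m$ transversal to the first ruling.

\begin{prop}\label{prodd}
For every $p\in Y_m(k)$ one has $B_pY_m\approx Y_{m+1}$. Consequently, any two surfaces obtained from $\P^2$ by the same number of successive blow-ups of rational points are equivalent.
\end{prop}

\begin{proof}
Let $C_0,\dots,C_m$ be the string of $Y_m$. If $p$ is not on it, then $B_pY_m=Y(m,1)$ and we use \eqref{eqY}.

Suppose that $p$ lies on exactly one component $C_l$. Contract onto $C_l$ and pass to $\F_0$ by a fibrewise equivalence. We get chains $Z_1,Z_2$ of lengths $l$ and $m-l$, transversal to the first ruling, and the point $p$. Their supports are distinct points of one fibre of the first ruling, so they lie on distinct fibres of the second. By Lemma~\ref{lefibre} for the second ruling, we can move $Z_2$ into another fibre of the first ruling while fixing $Z_1$ and $p$. Blowing up $Z_1$ and $p$ now gives a string of length $l+1$. Contracting it onto an end component gives a Hirzebruch surface with a chain of length $l+1$, and leaves $Z_2$ unchanged. Hence $B_pY_m\approx Y(l+1,m-l)\approx Y_{m+1}$.

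Suppose finally that $p=C_l\cap C_{l+1}$. Contract onto $C_l$ and pass to $\F_0$ as before. Let $o$ be the support of $Z_2$ and let $E$ be the exceptional curve over $o$. Then $p$ is the point of $E$ given by the direction of the fibre of the first ruling. By Lemma~\ref{lefibre} for the first ruling, we can make $Z_2$ transversal to both rulings without changing this description of $p$. By Lemma~\ref{lemove}, we can then move $Z_1$, without changing anything near $o$ to high order, to a chain that is transversal to the second ruling and supported on its fibre through $o$.

For the second ruling, the blow-up of $Z_1$ and $Z_2$ has a string of length $m$. The component $E$ meets the others only in the direction of the fibre of the second ruling and, if $Z_2$ has length $\geq2$, in the direction of $Z_2$. Neither of these is $p$. So $p$ lies on exactly one component, and the previous case applies with the rulings exchanged.

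The last assertion follows by induction, starting from $\F_1\approx Y_0$.
\end{proof}

\section{Equivalences of $\P^2$ and $n$-transitivity}\label{setrans}

In this section $k$ is infinite and has a quadratic extension, which need not be separable. Let $N$ be its norm form on $k^2$, and put $B(u,v)=N(u+v)-N(u)-N(v)$. The maps below adapt the twisting maps of \cite{HM}. Reflections in pencils of conics are also used in \cite{LS}.

Write the points of $\P^2$ as $(u:w)$, where $u$ has two coordinates. For a linear form $\lambda$ on $k^2$, consider the pencil of conics
\[
t=\bigl(N(u)-\lambda(u)w:w^2\bigr).
\]
It has no rational base point. Let $v\colon\P^1\to\P^1$ be a morphism, whose values we regard as directions in the $u$-plane. Define
\[
\sigma_v(u:w)=\Bigl(u+\frac{\lambda(v)w-B(u,v)}{N(v)}\,v:w\Bigr),\qquad v=v\bigl(t(u:w)\bigr).
\]
For constant $v$, this is a linear involution preserving $N(u)-\lambda(u)w$ and $w$. It exchanges the two points in which a line of direction $v$ meets a conic of the pencil. So in general $\sigma_v$ preserves $t$ and is a birational involution. It is regular at all rational points, because $N$ is anisotropic. Hence it is an equivalence.

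\begin{thm}\label{thtrans}
The self-equivalences of $\P^2$ act $n$-transitively on $\P^2(k)$ for every $n$.
\end{thm}

\begin{proof}
Passing through an auxiliary $n$-tuple, it suffices to send a point $p$ to another point $p'$ while fixing given points $q_1,\dots,q_r$ different from both. We may assume that all of them lie in the chart $w=1$ and that $p=0$. In this chart $t=N-\lambda$.

Choose $\lambda$ with $\lambda(p')=N(p')$ and $\lambda(q_i)\neq N(q_i)$ for all $i$. This is possible because $k$ is infinite. Indeed, the first condition defines a line of forms $\lambda$. If $q_i$ is not proportional to $p'$, it excludes one form on this line. If $q_i=\kappa p'$, it excludes none, since $\kappa\neq\kappa^2$. Thus $t(p)=t(p')=0$ and $t(q_i)\neq0$.

Let $v_0$ be a constant direction not parallel to $p'$. Then $p''=\sigma_{v_0}(p)$ differs from $p'$, and $t(p'')=0$. By interpolation, choose $v$ such that $v(0)$ is the direction of $p'-p''$ and $v(t(q_i))=v_0$ for all $i$. Then $\sigma_v\circ\sigma_{v_0}$ sends $p$ to $p'$ and fixes every $q_i$.
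\end{proof}

\begin{prop}\label{preven}
Any two surfaces obtained from $\P^2$ by the same number of successive blow-ups of rational points are equivalent.
\end{prop}

\begin{proof}
By Theorem~\ref{thtrans}, it is enough to show that such a surface is equivalent to a blow-up at distinct points of $\P^2$. By induction we may assume that the first centres $p_1,\dots,p_m$ are distinct points of $\P^2$, and that the last centre $p$ lies on the exceptional curve $E$ over $p_1$. Regard $p_2,\dots,p_m,p$ as distinct points of $\F_1=B_{p_1}\P^2$.

The complement in $\F_1$ of a line disjoint from $E$ is the total space of $\SO(-1)$, with zero section $E$. Translation by a section of $\SO(-1)$ over the affine curve $C$ of Section~\ref{seHirz} is a self-equivalence of $\F_1$. We can prescribe the values of this section at finitely many rational points. Since $k$ is infinite, we can therefore move all of $p_2,\dots,p_m,p$ off $E$.
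\end{proof}

\section{Quadrics and del Pezzo surfaces}\label{sedp}

If $k$ is infinite and $F/k$ is finite, the Weil restriction to $k$ of a nonempty open subset of $\A^2_F$ defined over $k$ is a nonempty open subset of an affine space. So a surface over an infinite field has points with any given simple residue field. If that field is separable, the geometric points can be taken in general position.

For $L$ separable, let $\ell_1,\ell_2$ be the classes of the rulings of $Q_L^s$, and put
\[
H=\ell_1+\ell_2,\qquad\alpha=\ell_1-\ell_2 .
\]
Then $H^2=2$, $\alpha^2=-2$, and $\alpha$ spans $V_L$.

\begin{prop}\label{prquad}
Let $L,L'$ be nonisomorphic separable quadratic extensions. Then $Q_L\approx Q_{L'}$ if and only if $k$ has an extension of odd degree $>1$.
\end{prop}

\begin{proof}
The field $k$ is infinite, as it has two quadratic extensions. Suppose that it has a simple extension $F$ of odd degree $d>1$. Let $T$ be the blow-up of $Q_L$ at a general point with residue field $L'$, and let $E_1,E_2$ be the geometric exceptional curves. The class $f=H-E_1-E_2$ defines a conic bundle $\pi\colon T\to\P^1$. Put $\beta=E_1-E_2$. It spans $V_{L'}$, and
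\begin{equation}\label{eqmod2}
\beta\equiv K_T,\qquad\alpha\equiv K_T+f\pmod 2 .
\end{equation}

Choose $x\in T(F)$ on a smooth fibre, such that $\pi(x)$ generates $F$. Such a point exists because the Weil restriction of $\pi$ is generically smooth, hence dominant, and generating $F$ is a nonempty open condition. Blow up $x$, with exceptional curve $R$, and contract the strict transform $R'$ of the fibre. This is an equivalence from $T$ to a smooth conic bundle $T'$ of degree $6$ and Picard rank $2$. By Theorem~\ref{thlinks}, $T'$ is the blow-up of a smooth quadric $Q'$ of Picard rank one at a point of degree $2$. Define $\alpha',\beta'$ on $T'$ in the same way as $\alpha,\beta$ on $T$.

The classes $\alpha,\beta$ are orthogonal to the geometric components of $R$ and $R'$, so they descend to $T'$. They span the only nontrivial constituents of $\Pic(T'^s)\otimes\Q$, and $V_L\not\simeq V_{L'}$. Hence $\{\pm\alpha',\pm\beta'\}=\{\pm\alpha,\pm\beta\}$. On the common blow-up we have $K_T+R=K_{T'}+R'$ and $R+R'=df$. As $d$ is odd, \eqref{eqmod2} gives
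\[
\beta'\equiv K_{T'}\equiv K_T+f\equiv\alpha\pmod2 .
\]
Since $\alpha\not\equiv\beta$, this forces $\beta'=\pm\alpha$ and $\alpha'=\pm\beta$. Therefore $Q'\simeq Q_{L'}$, and $Q_L\approx T\approx T'\approx Q_{L'}$.

Conversely, suppose that all nonrational points have even degree and that $Q_L\approx Q_{L'}$. Take a common resolution $W$ that blows up only nonrational points on both sides. There is an orthogonal decomposition
\[
\Pic W^s=\Pic Q_{L'}^s\oplus\bigoplus_{i,j}\Z E_{ij}.
\]
Here, for fixed $i$, the $E_{ij}$ are the conjugate total exceptional classes over the $i$-th centre of $W\to Q_{L'}$. If this centre has degree $d_i$, then $E_i=\sum_jE_{ij}$ has square $-d_i$. In particular, the product of any two $G$-invariant classes is even.

Pull $H$ and $\alpha$ back from $Q_L$. Since $V_L$ does not occur in $\Pic(Q_{L'}^s)\otimes\Q$, we have $\alpha=\sum c_{ij}E_{ij}$. As $G$ acts on $\alpha$ by signs, $c_i=|c_{ij}|$ does not depend on $j$. Thus $2=\sum_ic_i^2d_i$. So exactly one $c_i$ is nonzero, and for this index $c_i=1$ and $d_i=2$. It follows that $H\equiv\alpha\equiv E_i\pmod2$. Write $H=E_i+2D$. The class $D$ is $G$-invariant, so
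\[
2=H^2=-2+4E_i\cdot D+4D^2\equiv-2\pmod 8,
\]
a contradiction.
\end{proof}

The links used in the next two proofs belong to the lists of \cite{Isk96,BFSZ}. We need to know that they exist and to identify their targets.

\begin{prop}\label{prsextic}
Any two surfaces $D_{J,L}$ and $D_{J',L'}$ are equivalent.
\end{prop}

\begin{proof}
Over a finite field they are isomorphic, so let $k$ be infinite. Blow up a general point of $D_{J,L}$ with residue field $L'$. On the resulting quartic del Pezzo surface, the two classes $h_j-E_1-E_2$ are disjoint $(-1)$-curves, permuted like the embeddings of $L$. Contracting them gives a smooth sextic with representation $\Q\oplus V_J\oplus V_{L'}$, which is $D_{J,L'}$.

Now blow up a general point of $D_{J,L'}$ with residue field $J'$. Let $A$ be the anticanonical class of $D_{J,L'}$. On the resulting cubic surface, the three classes $A-f_i-E_1-E_2-E_3$ are disjoint $(-1)$-curves, permuted like the embeddings of $J$. Contracting them gives $D_{J',L'}$. None of the centres is rational.
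\end{proof}

\begin{prop}\label{prquintic}
Let $L$ be a quadratic extension and $M$ a separable quintic extension. If $L$ is separable, then $D_M$ is equivalent to a smooth quadric of Picard rank one. If $L$ is inseparable, then $D_M\approx Q_L$.
\end{prop}

\begin{proof}
Put $D=D_M$ and $A=-K_D$. There is a point $P\in D$ with residue field $L$. For infinite $k$ we take it in an open subset of $D$ that is also open in $\A^2$. For $k$ with $q$ elements, Frobenius and its square have trace $0$ on $\Pic D^s$, so $\#D(L)=q^4+1>q^2+1=\#D(k)$. Let $T=B_PD$, with exceptional curve $E$.

We claim that $-K_T=A-E$ is ample. The surface $D\subset\P^5$ is an intersection of quadrics and contains no line defined over $k$. So the line $\ell$ spanned by $P$ meets $D$ exactly in the scheme $P$. Projection from $\ell$ is then a morphism on $T$, given by sections of $A-E$, and it is finite on $E$. Any other geometric curve that it contracts lies in a plane through $\ell$. It is therefore a line through a point of $P$, or a smooth conic containing $P$. There is no such line, because $D$ still has Picard rank one over $L$. There is no such conic either: a conjugate conic of another class would also contain $P$, whereas conics of different classes have intersection number $1$. This proves the claim.

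The second contraction of $T$ gives a link of kind (d). By Lemma~\ref{lenum}, it contracts a curve $E'$ either to a point of degree $2$ on a quintic, or to a point of degree $5$ on a quadric. In the first case $E'=sA-tE$ would satisfy $5s^2-2t^2=-2$ and $5s-2t=2$. The only integral solution is $E'=E$, which is excluded. Hence $D\approx Q_{L'}$ for some quadratic extension $L'$. If $L$ is separable, then $T$ is smooth, and so is $Q_{L'}$.

Let $L=k(\sqrt a)$ be inseparable. We can choose $a$ and affine coordinates so that $P=\{x^2=a,\ y=0\}$. The chart $x^2-a=yy'$ shows that $T$ has exactly one nonsmooth point, and that its residue field is $L$. The quadric $Q_{L'}$ has at most one nonsmooth point, with residue field $L'$. The centre of $T\to Q_{L'}$ has degree $5$ and the characteristic is $2$, so it is a smooth separable point. Thus the two nonsmooth points correspond, and $L'\simeq L$.
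\end{proof}

\begin{prop}\label{prrigid}
If $k$ has no quadratic extension and $D_M\approx D_{M'}$, then $M\simeq M'$.
\end{prop}

\begin{proof}
We use the classical Noether--Fano method. Consider the equivalences $\psi\colon S\rat D_{M'}$, where $S$ is a del Pezzo surface of degree $5$ and Picard rank one such that $V_M$ occurs in $\Pic(S^s)\otimes\Q$. By hypothesis there is one. Resolve $\psi$ by blowing up nonrational points $x_i$ of degrees $d_i$, and call the result $W$. Let $E_i$ be the total exceptional classes and put $A=-K_S$. The pull-back of $-K_{D_{M'}}$ is a nef class
\[
\Gamma=nA-\sum m_iE_i,\qquad n\geq1,\quad m_i\geq0,\quad 5=\Gamma^2=5n^2-\sum d_im_i^2 .
\]
Choose $S$ and $\psi$ with $n$ minimal.

Suppose that some $m_i$ exceeds $n$. Multiplicities do not increase at infinitely near points, so there is a point $x$ of $S$ itself with multiplicity $m>n$. Its degree $d$ satisfies $dm^2<5n^2$. Since $d\neq1,2$, we have $d=3$ or $4$. On $T=B_xS$ the classes $A$ and $nA-mE$ are nef, and $-K_T=A-E$ lies strictly inside the cone that they span. So $T$ is a del Pezzo surface.

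By Theorem~\ref{thlinks} and Lemma~\ref{lenum}, the second contraction $T\to S'$ has a quintic as target and a centre of degree $d$. The link $S\rat S'$ is therefore an equivalence. The irreducible representation $V_M$ has dimension $4$, so it does not occur in a permutation representation of degree $\leq4$. Hence it occurs in $\Pic(S'^s)\otimes\Q$. Pushing the identity
\[
nK_T+(nA-mE)=(n-m)E
\]
forward to $S'$ shows that the integer $n'$ attached to $S'\rat D_{M'}$ is less than $n$. This contradicts minimality.

Thus $m_i\leq n$ for all $i$, and $nK_W+\Gamma=\sum(n-m_i)E_i$ is effective. Its product with $\Gamma$ is $5(1-n)$, so $n=1$. Then all $m_i$ vanish and $\psi$ is an isomorphism. Hence $V_M\simeq V_{M'}$, and $M\simeq M'$.
\end{proof}

\section{Proof of Theorem~\ref{thmain}}\label{semain}

Statement 1 follows from Proposition~\ref{prb} and Theorem~\ref{thlist}. For statement 2 we compare the surfaces in the list of Theorem~\ref{thlist}.

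Suppose first that $k$ has no extension of odd degree $>1$. Then $k$ is infinite. It also has a quadratic extension. Indeed, $G$ is a pro-$2$-group by Sylow's theorem, and if $G$ is trivial then $k$ is imperfect of characteristic $2$. By Proposition~\ref{preven}, the blow-ups of $\P^2$ form one class for each $b\geq1$. By Lemma~\ref{leHirz}, $\F_0$ gives a second class with $b=2$. There are no surfaces $D_M$ or $D_{J,L}$, and the smooth quadrics $Q_L$ are pairwise inequivalent by Proposition~\ref{prquad}. This is exception (a).

Suppose now that $k$ has an extension of odd degree $>1$. By Lemma~\ref{leHirz} and Proposition~\ref{prodd}, there is one class for each $b\geq1$. By Proposition~\ref{prsextic}, there is at most one class with $b=-1$. It remains to consider $b=0$.

If $k$ has a separable quadratic extension, then all smooth $Q_L$ are equivalent by Proposition~\ref{prquad}, and every $D_M$ is equivalent to them by Proposition~\ref{prquintic}. If $k$ has quadratic extensions but only inseparable ones, fix one of them, $L$. The list then contains only the $D_M$, and all of them are equivalent to $Q_L$ by Proposition~\ref{prquintic}. If $k$ has no quadratic extension, the list again contains only the $D_M$, and they are pairwise inequivalent by Proposition~\ref{prrigid}. This is exception (b).\qed

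\section{Particular fields}\label{sefields}

\begin{proof}[Proof of Corollary~\ref{comain}]
These fields have separable extensions of degrees $2$ and $3$. So all values $b\geq-1$ occur, and neither exception applies. If $k$ has $q$ elements, blowing up a rational point adds $q$ rational points, and blowing up any other point adds none. Hence $\#X(k)=q^2+b(X)\,q+1$.
\end{proof}

\begin{ex}
Over $\R$ we are in case (a), and $\C$ is the only quadratic extension. The classes are those of $Q_\C$, of $\P^1\times\P^1$, and of the blow-up of $\P^2$ at $m\geq0$ real points. Their real loci are the sphere, the torus, and the connected sum of $m+1$ projective planes. These are pairwise nondiffeomorphic, which gives the theorem of \cite{BH}. The same list holds over every real closed field.
\end{ex}

\begin{ex}
Let $k$ be a $p$-adic field whose residue field has $q$ elements. A nonempty compact analytic surface over $k$ is a finite disjoint union of balls, and it is classified by their number modulo $q-1$ \cite{Ser}. This number is $3$ for $\P^2(k)$, and it increases by $1$ when a rational point is blown up. For $X(k)$ it is therefore $b(X)+2$. So every nonempty compact analytic surface has infinitely many rational models, and they are indexed by the integers $b\geq-1$ in one residue class modulo $q-1$.
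\end{ex}

\begin{ex}
Both exceptions can produce infinitely many classes with $b=0$. The fixed field of a Sylow $2$-subgroup of the absolute Galois group of $\Q$ is of type (a), and the quadratic extensions of $\Q$ remain distinct over it. The field of complex numbers constructible by ruler and compass is of type (b), and the cyclic quintic extensions of $\Q$ remain distinct over it.
\end{ex}

\end{document}
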